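\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pl}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\mathrm{dv}}
\newcommand{\pf}{\noindent\textsl{Proof}: }

\begin{document}
\title[Piecewise analytic anisotropic conductivities]{The Calder\'on problem for piecewise analytic anisotropic conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimension at least three, we prove that a piecewise real analytic anisotropic conductivity is determined, up to a bi-Lipschitz change of variables, by its Dirichlet-to-Neumann map on any smooth open part of the boundary. The interfaces are unknown, need not be analytic, and may meet. The same holds for compact Riemannian manifolds whose pieces are real analytic or Einstein.
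\end{abstract}
\maketitle

\section{Introduction}\label{intro}

We study Calder\'on's problem in dimension $n\geq 3$ for media which are both anisotropic and discontinuous. We show that boundary measurements on an open set determine a piecewise analytic Riemannian manifold, and we deduce the anisotropic version of the theorem of Kohn and Vogelius \cite{KV2} on piecewise analytic conductivities.

Let $X$ be a connected, relatively compact open set with non-empty Lipschitz boundary in a smooth $n$-manifold. Let $g$ be a measurable Riemannian metric on $X$, bounded above and below by positive multiples of a smooth metric on the ambient manifold. The distance $d$, Lipschitz conditions and the Hausdorff measure $\mc H^{n-1}$ refer to that smooth metric. Let $\Gamma\subset\pl X$ be a non-empty open set which is a smooth hypersurface. For $f\in C_0^\infty(\Gamma)$, let $u^f\in H^1(X)$ be the weak solution of $\Delta_gu=0$, $u|_{\pl X}=f$. The Dirichlet-to-Neumann (DN) map $\mc N$ on $\Gamma$ is given by
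\[
\langle \mc Nf,f'\rangle=\int_X\langle du^f,du^{f'}\rangle_g\,\dv_g,\qquad f,f'\in C_0^\infty(\Gamma).
\]

We now describe the metrics we allow. A point of $X$ is \emph{regular} if, near it, $g$ is real analytic in some smooth chart. Let $B=\{|z|<r\}$ be a ball in smooth coordinates $z=(z_0,\dots,z_{n-1})$ centred at $p\in\bar X$. We call $D=B\cap\{z_0>0\}$ a \emph{side} at $p$, with \emph{face} $\Sigma=B\cap\{z_0=0\}$, if $D\subset X$ and $g$ agrees on $D$ with a smooth metric $\hat g$ on $B$ such that one of the following holds:
\begin{itemize}
\item[(A)] $\hat g$ is real analytic on $B$ in some smooth chart, not necessarily $z$;
\item[(E)] $\ric(\hat g)=\la\hat g$ in $D$, for a constant $\la$ which may depend on the side.
\end{itemize}
A point of $X$ is an \emph{interface point} if, for some such ball, both halves $D^\pm=B\cap\{\pm z_0>0\}$ are sides. No relation between the two halves is required. Regular points are interface points. The remaining points of $X$ form a relatively closed set $S$, and we call $(X,g)$ \emph{piecewise analytic} if $\mc H^{n-1}(S)=0$. Edges and junctions of the interfaces belong to $S$, and nothing else is assumed about them.

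\begin{theo}\label{th1}
Let $(X_1,g_1)$ and $(X_2,g_2)$ be piecewise analytic, of dimension $n\geq3$. Let $\Gamma$ be a smooth open part of both boundaries, the two copies being identified by a diffeomorphism. Suppose that at some point $p\in\Gamma$ each metric has a side with face in $\Gamma$. Then the DN maps on $\Gamma$ are equal if and only if there is a bi-Lipschitz homeomorphism $F:\bar X_1\to\bar X_2$ such that
\[
F|_\Gamma=\Id,\qquad F^*g_2=g_1\ \text{ almost everywhere}.
\]
The map $F$ is an analytic isometry near each point $x$ such that $x$ and $F(x)$ are regular.
\end{theo}

Next let $\Omega\subset\rr^n$ be a bounded connected Lipschitz domain. A conductivity is a symmetric matrix function $\sigma$ on $\Omega$ with $C^{-1}\leq\sigma\leq C$. Its DN map is defined as above, from the energy $\int\sigma\nabla u\cdot\nabla u$. We call $\sigma$ \emph{piecewise analytic} if there is a compact set $E$, with $\pl\Omega\subset E\subset\bar\Omega$, having two properties. Outside a closed $\mc H^{n-1}$-null set, $E$ is a smooth embedded hypersurface. On each component of $\Omega\setminus E$, $\sigma$ is the restriction of a matrix function which is analytic near the closure of that component. Finite polyhedral and subanalytic partitions are examples. If these matrix functions are constant, we call $\sigma$ \emph{piecewise constant}.

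\begin{theo}\label{th2}
Let $n\geq 3$ and let $\sigma_1,\sigma_2$ be piecewise analytic conductivities on $\Omega$, with possibly different partitions. If their DN maps agree on a non-empty smooth open set $\Gamma\subset\pl\Omega$, then there is a bi-Lipschitz homeomorphism $F$ of $\bar\Omega$, equal to the identity on $\Gamma$, such that
\begin{equation}\label{push}
\sigma_2\circ F=\frac{DF\,\sigma_1\,DF^{T}}{|\det DF|}\qquad\text{almost everywhere}.
\end{equation}
If both conductivities are piecewise constant, $F$ is locally affine outside a closed null set. If both are scalar, $F=\Id$.
\end{theo}

The invariance \eqref{push} goes back to Tartar, see \cite{KV1}. In the plane, and for data on the whole boundary, it is the only obstruction even for bounded measurable conductivities \cite{ALP}. For $n\geq3$, uniqueness modulo this invariance was proved for analytic metrics by Lee and Uhlmann \cite{LeU}, Lassas and Uhlmann \cite{LU}, and Lassas, Taylor and Uhlmann \cite{LTU}; see \cite{CJLT,CLLT} for recent extensions. Guillarmou and S\'a Barreto \cite{GS} proved it for Einstein metrics, and a proof for all smooth metrics has been announced in \cite{OAI}. None of these results allows the metric to jump.

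For discontinuous anisotropic media in dimension $n\geq3$, the results known to us remove the invariance by an ansatz. Alessandrini and Gaburro \cite{AG} determine one piecewise analytic scalar parameter in a known family of tensors. Piecewise constant tensors with curved interfaces are determined in \cite{ADG} for a known partition, in \cite{ADGS} for layered media, and, for elasticity, in \cite{CHN} for subanalytic partitions. Kirpichnikova and Kurylev \cite{KK} recover Riemannian polyhedra, but from data at all frequencies. To our knowledge, the case of a general piecewise analytic tensor was open.

Some hypotheses of the kind made here are needed. The cloaks of \cite{GLU} show that ellipticity cannot be dropped, and \cite{DKN} gives H\"older continuous counterexamples with partial data. We do not treat pieces which are merely smooth, or interfaces which are nowhere smooth.

For Einstein pieces we use the idea of \cite{GS}. An Einstein metric is analytic in the interior, but possibly not at the boundary. Guillarmou and S\'a Barreto get past this hypersurface by recovering the Taylor series of the metric on it and using uniqueness for the Cauchy problem, first for the metric and then for the Green function. The analytic continuation of \cite{LTU} can then begin. We carry out a similar crossing at each interior interface.

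This raises two difficulties. The first is that no DN map is given on an interface. We produce matching Cauchy data there by solving a Dirichlet problem on a small crack, whose solution is determined on the known side by the Green function. The second is that the interfaces of the two media need not correspond, since a change of variables can create or erase them. We use the singularity of the Green function to show that the partially constructed isometry is bi-Lipschitz up to its frontier. The junctions of one medium are then negligible in the other, and invariance of domain reduces the remaining cases to a single crossing.

Throughout, \emph{harmonic} means weakly harmonic for the metric under consideration. Analyticity at regular points refers to geodesic normal coordinates, which are analytically related to any chart in which the metric is analytic.

\section{Acknowledgments}

Several ideas below are borrowed. The scheme of Section \ref{boundary} and the use of harmonic coordinates in Proposition \ref{side} come from \cite{GS}. Unique continuation for Einstein metrics was also proved by Biquard \cite{Bi} and by Anderson and Herzlich \cite{AH}. Labelling points by their Green functions is the method of \cite{LTU}. The idea of moving boundary data inwards through the known part of a discontinuous medium is found in \cite{KV2,Is}, and it is used in \cite{ADG,CHN}.

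\section{Inverse problem for piecewise analytic manifolds}

\subsection{Unique continuation and the Green function}

Let $(X,g)$ be piecewise analytic. All points of a side are regular; in case (E) this is the theorem of DeTurck and Kazdan \cite{DK}. Hence the non-regular points form a null set. Harmonic functions are analytic near regular points.

We shall use the fact that a relatively closed $\mc H^{n-1}$-null set does not disconnect a connected open set. Indeed, two points of a coordinate ball which lie outside this set are joined by a broken line avoiding it, because its central projections from these points have measure zero.

Let $D$ be a side with face $\Sigma$, and let $u\in H^1(D)$ be harmonic near $\Sigma$. The \emph{flux} of $u$ is the distribution on $\Sigma$ given by
\[
w|_\Sigma\mapsto\int_D\langle du,dw\rangle_g\,\dv_g,
\]
where $w$ is smooth, compactly supported in $D\cup\Sigma$, and supported near $\Sigma$.

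We recall Aronszajn's theorem \cite{Ar}. Let $a^{jk}$ be smooth and positive definite on a connected open set, and let $w$ be a smooth vector valued function with $|a^{jk}\pl_j\pl_kw|\leq C(|w|+|\pl w|)$. If $w$ vanishes on a non-empty open subset, then $w=0$.

\begin{lem}\label{ucp}
{\rm(i)} A harmonic function $u\in H^1(D)$ on a side, whose trace and flux vanish on the face, is zero.

{\rm(ii)} A harmonic function on a connected open set $O\subset X$ which vanishes on a non-empty open subset is zero.
\end{lem}
\pf In (i), the extension of $u$ by zero is harmonic on $B$ for the smooth metric $\hat g$, so Aronszajn's theorem applies.

For (ii), let $Z$ be the interior of the zero set, and let $x\in O\setminus S$ belong to $\bar Z$. Take a ball in $O$ about $x$ whose halves $D^\pm$ are sides. One of them meets $Z$, say $D^+$, and $u=0$ on $D^+$ by analyticity. Then the trace and flux of $u|_{D^-}$ vanish, so $x\in Z$ by (i). Since $O\setminus S$ is connected and dense in $O$, we get $u=0$.
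\qed\medskip

Let $G$ be the Dirichlet Green function of $\Delta_g$. We need the following facts, which hold for bounded measurable coefficients \cite{LSW,GW}. The function $G:X\times X\to(0,\infty]$ is symmetric and continuous. For fixed $y$, $G(\cdot,y)$ is harmonic outside $y$ and tends to $0$ at $\pl X$. For $h\in C_0^\infty(X)$, the function $Gh=\int G(\cdot,y)h(y)\,\dv_g(y)$ is the solution in $H^1_0(X)$ of $\Delta_gw=h$, with $\Delta_g\geq 0$. For each compact $K\subset X$,
\begin{equation}\label{green}
C_K^{-1}d(x,y)^{2-n}\leq G(x,y)\leq C_K\,d(x,y)^{2-n},\qquad x,y\in K.
\end{equation}
Finally, the functions $u^f$ are continuous on $\bar X$.

\begin{lem}\label{sep}
If $x,x'\in X$ and $G(x,\cdot)=G(x',\cdot)$ on a non-empty open set, then $x=x'$.
\end{lem}
\pf By Lemma \ref{ucp}, the two functions agree on $X\setminus\{x,x'\}$. If $x\neq x'$, only one of them is bounded near $x$, by \eqref{green}.
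\qed

\subsection{Harmonic coordinates and the determination of a side}

The next statement will be applied both at the boundary and at the interfaces.

\begin{prop}\label{side}
For $i=1,2$, let $D_i$ be a side of $g_i$. Identify neighbourhoods of the centres in the two faces by a diffeomorphism, and call the result $\Sigma$, with centre $p$. Suppose that, for each $\varphi\in H^{1/2}$ with compact support in $\Sigma$, there are harmonic functions $u_i\in H^1(D_i)$ with trace $\varphi$ on $\Sigma$ and with equal fluxes on $\Sigma$. Suppose also that one can take $u_1\geq0$ when $\varphi\geq0$. Then there is a smooth isometry between neighbourhoods of $p$ in $D_1\cup\Sigma$ and in $D_2\cup\Sigma$ which is the identity on $\Sigma$.
\end{prop}
\pf We may shrink $\Sigma$. Write $\hat g_i=dt^2+h_i(t)$ in normal coordinates for $\Sigma$, with $t>0$ in $D_i$. Embed a neighbourhood of $\Sigma$ in $D_i\cup\Sigma$ isometrically as an open part of a smooth compact Riemannian manifold with boundary. Let $\Lambda_i$ be the DN map of that manifold, with values in densities.

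The function $u_i$ and the harmonic extension of $\varphi$ to that manifold have the same trace on $\Sigma$, so their difference is smooth up to $\Sigma$. Therefore $(\Lambda_1-\Lambda_2)\varphi$ is smooth on $\Sigma$ for every $\varphi$. Now $\Lambda_1$ and $\Lambda_2$ are classical pseudodifferential operators. If their full symbols differed over $\Sigma$, their difference would be elliptic, of some order, at some covector. A $\varphi$ singular at that covector would give a contradiction. So the full symbols agree.

The principal symbol of $\Lambda_i$ is $|\xi|_{h_i(0)}\sqrt{\det h_i(0)}$, which determines $h_i(0)$ because $n\geq3$. Lee and Uhlmann \cite{LeU} proved that, for $n\geq 3$, the full symbol determines the Taylor series of the metric in normal coordinates. Thus
\begin{equation}\label{jets}
h_1(t)-h_2(t)=O(t^\infty)\quad\text{along }\Sigma.
\end{equation}
Let $\Theta$ be the local diffeomorphism which identifies the two systems of normal coordinates.

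Suppose first that both sides are of type (A). By \eqref{jets}, $d\Theta_p$ matches the curvature tensors at $p$ together with all their covariant derivatives. The two metrics then have the same Taylor series in geodesic normal coordinates centred at $p$, and they are analytic in these coordinates. Hence $I=\exp^{\hat g_2}_p\circ\, d\Theta_p\circ(\exp_p^{\hat g_1})^{-1}$ is an isometry from $\hat g_1$ to $\hat g_2$ near $p$.

As $\Sigma$ need not be analytic, we must check that $I=\Theta$ on $\Sigma$. Let $c$ be a curve in $\Sigma$ starting at $p$, let $(e_a)$ be a $\hat g_1$-parallel frame along $c$, and write $\dot c=\sum\alpha^ae_a$. By \eqref{jets}, $\Theta$ preserves the Levi-Civita connections at points of $\Sigma$. So $(\Theta\circ c,d\Theta\, e_a)$ and $(I\circ c,dI\,e_a)$ both solve the ordinary differential system
\[
\dot{\tilde c}=\sum\alpha^a\tilde e_a,\qquad \nabla^{\hat g_2}_{\dot{\tilde c}}\,\tilde e_a=0,
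\]
with the same initial data. It follows that $I=\Theta$ and $dI=d\Theta$ on $\Sigma$ near $p$. Thus $I$ fixes $\Sigma$ and sends $D_1$ to $D_2$ near $p$.

Suppose now that one side is of type (E), with constant $\la$. By \eqref{jets}, the tensor $\ric(\hat g)-\la\hat g$ of the other side vanishes to infinite order at $p$. Whichever its type, that side is therefore Einstein near $p$ with the same constant. We argue as in \cite{GS}.

Choose $\varphi_0,\dots,\varphi_{n-1}\in C_0^\infty(\Sigma)$ such that $\varphi_1,\dots,\varphi_{n-1}$ are coordinates on $\Sigma$ centred at $p$, and $\varphi_0\geq 0$ vanishes near $p$ but not identically. Let $x^i_j$ be the corresponding harmonic functions on $D_i$, with $x_0^1\geq0$. They are smooth up to $\Sigma$. The difference $v=x^1_j-x^2_j\circ\Theta$ satisfies $v=\pl_tv=0$ on $\Sigma$ and $\Delta_{g_1}v=O(t^\infty)$, so $v=O(t^\infty)$. By the strong maximum principle and Hopf's lemma, $\pl_tx^1_0(p)>0$. Hence, for $i=1,2$, the functions $x^i=(x^i_0,\dots,x^i_{n-1})$ are harmonic coordinates near $p$ in which $D_i$ is $\{x_0>0\}$.

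Written in these coordinates, $g_1$ and $g_2$ agree to infinite order on $\{x_0=0\}$. By \cite{DK}, they solve the same system
\[
g^{ab}\pl_a\pl_bg_{jk}=Q_{jk}(g,\pl g),
\]
with $Q$ smooth. Their difference $w$, extended by zero to $\{x_0<0\}$, is smooth and satisfies $|\hat g_1^{ab}\pl_a\pl_bw|\leq C(|w|+|\pl w|)$. It vanishes by Aronszajn's theorem, and $(x^2)^{-1}\circ x^1$ is the required isometry.
\qed

\subsection{Reconstruction near the boundary}\label{boundary}

From now on we assume the hypotheses of Theorem \ref{th1} and the equality of the DN maps. By an \emph{isometric embedding} of a non-empty connected open set $U\subset X_1$ we mean a homeomorphism $F$ of $U$ onto an open subset of $X_2$ such that $F$ and $F^{-1}$ are locally Lipschitz and $F^*g_2=g_1$ almost everywhere. Such a map preserves harmonic functions. It is smooth wherever both metrics are smooth, as one sees by pulling back harmonic coordinates. We call it a \emph{matching} if in addition
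\begin{equation}\label{match}
G_2(F(x),F(y))=G_1(x,y),\qquad x,y\in U.
\end{equation}

\begin{lem}\label{start}
There are a side $D_0\subset X_1$ at $p$ and a matching $F_0:D_0\to X_2$ such that $u_1^f=u_2^f\circ F_0$ on $D_0$ for all $f\in C_0^\infty(\Gamma)$.
\end{lem}
\pf By density, the DN maps agree on $H^{1/2}$ data compactly supported in $\Gamma$. The solutions of the Dirichlet problems thus satisfy the hypotheses of Proposition \ref{side}, the sign condition being the maximum principle. We obtain an isometry $F_0$ on a side $D_0$, smooth up to the face $\Sigma\subset\Gamma$ and equal to the identity there. The function $u_1^f-u_2^f\circ F_0$ has zero trace and flux on $\Sigma$, so it vanishes on $D_0$ by Lemma \ref{ucp}.

Let $h_1\in C_0^\infty(D_0)$, $h_2=h_1\circ F_0^{-1}$ and $w_i=G_ih_i$. Since $w_i\in H_0^1(X_i)$, the flux of $w_i$ paired with $f\in C_0^\infty(\Sigma)$ is
\[
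\int_{X_i}\langle dw_i,du_i^f\rangle_{g_i}\dv_{g_i}-\int_{X_i}h_iu_i^f\,\dv_{g_i}=-\int_{X_i}h_iu_i^f\,\dv_{g_i}.
\]
This is independent of $i$. So $w_1-w_2\circ F_0$ is harmonic in $D_0$ with zero trace and flux, and it vanishes. This proves \eqref{match}.
\qed\medskip

Any isometric continuation of a matching is again a single valued matching.

\begin{lem}\label{glue}
Let $F$ be a matching on $U$ and $F'$ an isometric embedding of $V$. If $F=F'$ on a non-empty open set $W\subset U\cap V$, then $F=F'$ on $U\cap V$, and together they define a matching on $U\cup V$.
\end{lem}
\pf Fix $y\in W$. The function $G_1(\cdot,y)-G_2(F'(\cdot),F(y))$ is harmonic on $V\setminus\{y\}$ and vanishes on $W\setminus\{y\}$. By Lemma \ref{ucp},
\[
G_2(F'(x),F(y))=G_1(x,y),\qquad x\in V,\ y\in W.
\]
The same identity holds with $F$ in place of $F'$ for $x\in U$. Lemma \ref{sep} in $X_2$ gives $F=F'$ on $U\cap V$. Lemma \ref{sep} in $X_1$ shows that the resulting map $\tilde F$ on $U\cup V$ is injective, so it is an isometric embedding.

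Now fix $x\in U\cup V$. The function $G_1(x,\cdot)-G_2(\tilde F(x),\tilde F(\cdot))$ is harmonic on $(U\cup V)\setminus\{x\}$ and vanishes on $W\setminus\{x\}$. It is therefore zero.
\qed\medskip

By this lemma, the union of all the matchings which extend $F_0$ is a matching. We denote it by $F:U\to X_2$ for the rest of this section. Its inverse is the maximal matching extending $F_0^{-1}$, so the two manifolds play symmetric roles. Let $A$ be the closure of $U$ in $X_1$, and $A'$ the closure of $F(U)$ in $X_2$.

\begin{lem}\label{closure}
The map $F$ extends to a homeomorphism $F:A\to A'$ which is bi-Lipschitz on compact sets.
\end{lem}
\pf Let $x_k\in U$ tend to $x\in X_1$, and let $x'\in\bar X_2$ be a limit point of $F(x_k)$. For $y\in U$ we have $G_2(F(x_k),F(y))\to G_1(x,y)>0$. Hence $x'\notin\pl X_2$, and $G_2(x',F(y))=G_1(x,y)$ for all $y\in U$. By Lemma \ref{sep}, $x'$ depends only on $x$. Thus $F$ extends continuously to $A$. In the same way $F^{-1}$ extends to $A'$, and the extensions are inverse to each other.

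By continuity, \eqref{match} holds on $A\times A$. Applying \eqref{green} in both manifolds, we find that $d(F(x),F(y))$ is comparable to $d(x,y)$ for $x,y$ in a compact subset of $A$.
\qed

\subsection{Reconstruction across an interface}

We first consider points at which there is no interface to cross.

\begin{lem}\label{regular}
If $x\in A$ and both $x$ and $F(x)$ are regular, then $x\in U$ and $F$ is an analytic isometry near $x$.
\end{lem}
\pf There are $r>0$ and neighbourhoods of $x$ and $F(x)$ at whose points the exponential maps are analytic diffeomorphisms on balls of radius $r$. Take $q\in U$ so close to $x$ that $q$ and $F(q)$ lie in these neighbourhoods and $x$ lies in the geodesic ball $V$ of centre $q$ and radius $r$. The analytic diffeomorphism $I=\exp_{F(q)}\circ\, dF_q\circ\exp_q^{-1}$ agrees with $F$ near $q$. So $I^*g_2=g_1$ near $q$, and then on $V$ by analyticity. Lemma \ref{glue} and the maximality of $U$ give $V\subset U$ and $F=I$ on $V$.
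\qed

\begin{lem}\label{smooth}
Let $D\subset U$ be a side at $x\in X_1$. Suppose that $g_2$ agrees on $F(D)$ with a smooth metric $\hat g_2$, defined on an open set containing $F(D)$ and $F(x)$. Then, near $x$, $F|_D$ is the restriction of a smooth diffeomorphism $\hat F$ defined on a neighbourhood of $x$.
\end{lem}
\pf The map $F$ is a smooth isometry on $D$. Take $q\in D$ close to $x$ on the geodesic normal to the face at $x$. If $y\in D$ is close enough to $x$, the coordinate $z_0$ is strictly monotone along the short $\hat g_1$-geodesic from $q$ to $y$. This geodesic therefore lies in $D$, and $F$ maps it to a $\hat g_2$-geodesic. So we can take $\hat F=\exp^{\hat g_2}_{F(q)}\circ\, dF_q\circ(\exp^{\hat g_1}_q)^{-1}$.
\qed\medskip

The following proposition is the crossing step.

\begin{prop}\label{cross}
Let $x\in A$. Suppose that $x$ and $F(x)$ are interface points, with sides $D_i^\pm$ and faces $\Sigma_i$, and that $D_1^+\subset U$. Suppose also that, near $x$, $F|_{D_1^+}$ is the restriction of a smooth diffeomorphism $\hat F$ taking $D_1^+$ to $D_2^+$ and $\Sigma_1$ to $\Sigma_2$. Then $x\in U$.
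\end{prop}
\pf Use $\hat F$ to identify a small ball $B=D^+\cup\Sigma\cup D^-$ about $x$ with its image. Then $F=\Id$ and $g_1=g_2$ on $D^+$, and $G_1=G_2$ on $D^+\times D^+$. Let $K\subset\Sigma$ be a closed disc centred at $x$, and let $\varphi\in H^{1/2}$ be compactly supported in the interior of $K$.

Let $u_1$ minimize the energy among the functions in $H^1_0(X_1)$ whose trace on $K$ is $\varphi$. If $\varphi\geq0$ then $u_1\geq0$, since $\max(u_1,0)$ is a competitor. The functional $w\mapsto\int\langle du_1,dw\rangle_{g_1}\dv_{g_1}$ on $H^1_0(X_1)$ vanishes when $w|_K=0$. It therefore equals $\mu(w|_K)$ for a bounded linear form $\mu$ on $H^{1/2}(K)$. Define $u_2\in H_0^1(X_2)$ using the same form, so that for $i=1,2$
\begin{equation}\label{crack}
\int_{X_i}\langle du_i,dw\rangle_{g_i}\dv_{g_i}=\mu(w|_K),\qquad w\in H^1_0(X_i).
\end{equation}
Each $u_i$ is harmonic outside $K$.

Let $h\in C_0^\infty(D^+)$. The functions $G_1h$ and $G_2h$ agree on $D^+$, and so they have the same trace on $K$. Taking $w=G_ih$ in \eqref{crack} gives
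\[
\int_{D^+}u_1h\,\dv_{g_1}=\mu(G_1h|_K)=\mu(G_2h|_K)=\int_{D^+}u_2h\,\dv_{g_2}.
\]
Thus $u_1=u_2$ on $D^+$, and $u_2$ also has trace $\varphi$ on $K$. For $w\in C_0^\infty(B)$, \eqref{crack} reads
\[
\int_{D^-}\langle du_i,dw\rangle_{g_i}\dv_{g_i}=\mu(w|_K)-\int_{D^+}\langle du_i,dw\rangle_{g_i}\dv_{g_i}.
\]
The right-hand side does not depend on $i$. So $u_1|_{D^-}$ and $u_2|_{D^-}$ have the same flux.

Proposition \ref{side}, applied on the interior of $K$, now gives an isometry $I$ from $(D^-\cup\Sigma,g_1)$ to $(D^-\cup\Sigma,g_2)$ near $x$, equal to the identity on $\Sigma$. The map which is $F$ on $D^+$ and $I$ on $D^-\cup\Sigma$ is a bi-Lipschitz isometric embedding of a neighbourhood of $x$. By Lemma \ref{glue} and maximality, $x\in U$.
\qed\medskip

It remains to bring the interfaces of the two media into the position required by Proposition \ref{cross}. We write $S_i$ for the exceptional set of $g_i$.

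\begin{lem}\label{mixed}
Let $x\in A\setminus S_1$ with $F(x)\notin S_2$. If one of the points $x$, $F(x)$ is regular, then $x\in U$.
\end{lem}
\pf By symmetry, we may assume that $F(x)$ is regular. Take a ball $B=D^+\cup\Sigma\cup D^-$ about $x$, whose halves are sides, so small that $F(A\cap B)$ lies in an open set of regular points. One of the halves meets $U$, say $D^+$. By Lemma \ref{regular}, $U\cap D^+$ is closed in $D^+$, so $D^+\subset U$.

Lemma \ref{smooth} provides $\hat F$. Since $F(x)$ is regular, the images under $\hat F$ of two small half-balls at $x$ are sides of type (A) at $F(x)$. Proposition \ref{cross} applies.
\qed

\begin{lem}\label{open}
If $x\in A\setminus S_1$ and $F(x)\notin S_2$, then $A$ contains a neighbourhood of $x$.
\end{lem}
\pf Take balls $B_i=D_i^+\cup\Sigma_i\cup D_i^-$ about $x$ and $F(x)$, whose halves are sides, with $F(A\cap B_1)\subset B_2$. Note that $B_2\cap S_2=\emptyset$. By Lemma \ref{mixed}, each of $D_1^\pm$ is either contained in $U$ or disjoint from it. We may assume $D_1^+\subset U$, and then $\Sigma_1\subset A$. It is enough to find one point of $\Sigma_1$ in $U$. For then $U$ meets $D_1^-$, so it contains $D_1^-$, and $B_1\subset A$.

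If $F(y)\notin\Sigma_2$ for some $y\in\Sigma_1$, then $F(y)$ is regular, and $y\in U$ by Lemma \ref{mixed}.

Otherwise $F$ is a continuous injection of $\Sigma_1$ into $\Sigma_2$. By invariance of domain, $F(\Sigma_1)$ is a neighbourhood of $F(x)$ in $\Sigma_2$. Since $F$ is continuous and injective on $A$, it maps a smaller half-ball $D\subset D_1^+$ at $x$ into $B_2\setminus\Sigma_2$. As $D$ is connected, its image lies in one side, which we may call $D_2^+$. The diffeomorphism $\hat F$ of Lemma \ref{smooth} then takes $\Sigma_1$ to $\Sigma_2$ and $D_1^+$ to $D_2^+$ near $x$. Proposition \ref{cross} gives $x\in U$.
\qed

\subsection{Proof of Theorem \ref{th1}}

The set $S'=\{x\in A: F(x)\in S_2\}$ is closed in $X_1$. By Lemma \ref{closure} it is the image of $A'\cap S_2$ under a locally Lipschitz map, so $\mc H^{n-1}(S')=0$. Therefore $O=X_1\setminus(S_1\cup S')$ is open, connected and dense. The set $A\cap O$ is non-empty and closed in $O$, and it is open by Lemma \ref{open}. Hence $A=X_1$. By symmetry $A'=X_2$, and $F:X_1\to X_2$ is a locally bi-Lipschitz homeomorphism.

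For almost every $x$, both $x$ and $F(x)$ are regular. By Lemma \ref{regular}, $F$ is an analytic isometry near such points, so $F^*g_2=g_1$ almost everywhere. In particular the differentials of $F$ and $F^{-1}$ are bounded. Since the $X_i$ are Lipschitz domains, $F$ extends to a bi-Lipschitz homeomorphism $\bar X_1\to\bar X_2$.

For $f\in C_0^\infty(\Gamma)$, Lemmas \ref{start} and \ref{ucp} give $u_1^f=u_2^f\circ F$ on $X_1$, and hence on $\bar X_1$ by continuity. Thus $f(y)=f(F(y))$ for all $y\in\Gamma$ and all such $f$, extended by zero outside $\Gamma$. This forces $F(y)=y$.

Conversely, composition with a map $F$ as in the statement preserves $H^1$, $H^1_0$, the energy, and boundary values supported in $\Gamma$. So the DN maps on $\Gamma$ are equal.
\qed

\section{Inverse problem for piecewise analytic conductivities}

\subsection{Invisible interfaces}

Take a triangulated polyhedron inside $\Omega$, and move one interior vertex slightly. This defines a piecewise affine homeomorphism $F$ of $\bar\Omega$ which is the identity near $\pl\Omega$. Let $\sigma_1$ be the identity matrix and define $\sigma_2$ by \eqref{push}. Then $\sigma_2$ is piecewise constant and discontinuous, and it has the same DN map as $\sigma_1$. So the map in Theorem \ref{th2} cannot in general be taken of class $C^1$, and the data do not determine the partition. This is why Lemma \ref{mixed} has to allow an interface of one medium to face a regular region of the other.

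\subsection{Proof of Theorem \ref{th2}}

Set $g_i=(\det\sigma_i)^{1/(n-2)}\sigma_i^{-1}$. Then $\sigma_i=\sqrt{\det g_i}\,g_i^{-1}$, so $g_i$ and $\sigma_i$ have the same DN map, and $F^*g_2=g_1$ is equivalent to \eqref{push}.

Let $E_i$ be the compact set associated with $\sigma_i$, and $E_i^0$ the closed $\mc H^{n-1}$-null set outside which it is a hypersurface. Points of $\Omega\setminus E_i$ are regular for $g_i$. At a point of $\Omega\cap E_i\setminus E_i^0$, each of two small half-balls bounded by $E_i$ lies in one component of $\Omega\setminus E_i$, and is therefore a side of type (A). Thus $(\Omega,g_i)$ is piecewise analytic. Near a point $p\in\Gamma\setminus(E_1^0\cup E_2^0)$, both $E_1$ and $E_2$ coincide with $\Gamma$. So both metrics have a side at $p$ with face in $\Gamma$, and Theorem \ref{th1} provides $F$.

Suppose that both conductivities are piecewise constant. Near each point outside the closed null set $E_1\cup F^{-1}(E_2)$, the map $F$ is an isometry between two constant metrics, and hence affine.

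Suppose finally that both are scalar. By \eqref{push}, $DF$ is conformal almost everywhere. Liouville's theorem for $1$-quasiconformal maps \cite{Ge} shows that $F$ is a M\"obius transformation. A M\"obius transformation which fixes an open piece of a hypersurface pointwise is either the identity, or the reflection in a sphere or hyperplane containing that piece. A reflection would exchange the two sides of $\Gamma$, whereas $F(\Omega)=\Omega$. Hence $F=\Id$, and we recover the conclusion $\sigma_1=\sigma_2$ of \cite{KV2}.
\qed

\end{document}
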